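\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Undecidability of generalized link homotopy]{Link homotopy and self $C_k$-equivalence are undecidable in $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algorithm of Habegger and Lin decides whether two links in the $3$-sphere are link homotopic. We show that there is no such algorithm for links in the solid torus, or in any compact orientable $3$-manifold with infinite fundamental group. The same holds for self $C_k$-equivalence, for every $k$. The number of components can be fixed, and every component can be null-homotopic.
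\end{abstract}

\maketitle

\section{Introduction}

Milnor introduced link homotopy in 1954, for links in orientable $3$-manifolds \cite{Mi}. The relation lets each component pass through itself, and was meant to make the classification of links tractable. In $S^3$ it does. Milnor classified links with three components, and Habegger and Lin \cite{HL} gave an algorithm for any number of components. An implementation is described in \cite{KM}.

Link homotopy is the first of a sequence of finer relations. A \emph{self $C_k$-move} is surgery on a simple tree clasper of degree $k$ \cite{Ha} whose $k+1$ leaves all grasp one component. These moves and ambient isotopy generate \emph{self $C_k$-equivalence}, and the case $k=1$ is link homotopy. Fleming and Yasuhara \cite{FY} determined which Milnor invariants survive these moves, and pointed to the problem of understanding the equivalence classes. Positive results in $S^3$ include the classification of two-component links for $k=2$ \cite{NO}, the recognition of the trivial class for $k=2$ \cite{Ya}, and results on self $C_k$-concordance \cite{CST}.

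Linking numbers and Milnor invariants have also been extended to other $3$-manifolds; see for example \cite{Sc, Ste}. Can such invariants be completed to a classification, as in $S^3$? We show that they cannot.

\medskip

\textbf{Theorem \ref{main}} \emph{Let $M$ be an orientable $3$-manifold whose fundamental group has an element of infinite order, and let $k\geq1$. There is a computable sequence of links in $M$ for which no algorithm decides, given $n$, whether the $n$th link is self $C_k$-equivalent to the first. All components are null-homotopic, and their number is bounded independently of $M$, $k$ and $n$.}

\medskip

The links are given by diagrams in a fixed solid torus in $M$. The hypothesis holds for every compact orientable $M$ with infinite fundamental group. Thus the Habegger--Lin algorithm has no analogue even for $S^1\times D^2$ or $S^1\times S^2$, and no computable family of invariants is complete there (Corollary \ref{noinv}). The theorem also has a version in $S^3$: the problem becomes undecidable as soon as one unknotted component is denied self moves (Example \ref{sphere}). Undecidability has long been known for knots in high dimensions \cite{NW}, but I know of no earlier result of this kind for link homotopy of classical links.

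The proof makes Milnor's link group simulate a machine with two counters. A counter is the distance, in the universal cover, between two meridians that occur in a commutator. Simulating counter machines by commutator relations is the idea behind Kharlampovich's finitely presented solvable group with unsolvable word problem \cite{Kh}, and our machine computes one of Conway's functions \cite{Co}. The difficulty is that the relations of a link group cannot be prescribed: there is one for each component, and it says that a meridian commutes with a longitude. We get around this by attaching a pair of auxiliary components to each relation we want. The passage from $k=1$ to general $k$ uses Bing doubling, band sums and a proposition of \cite{FY}.

\section{Link groups and pure braids}

Links are piecewise linear, ordered and oriented. We write $[g,h]=ghg^{-1}h^{-1}$, and $\gamma_j$ for the lower central series, with $\gamma_1G=G$. If $c$ is a component of a link $J\subset M$, let $N_c\subset\pi_1(M\setminus J)$ be the normal closure of its meridian. Put
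\[
\G_k(J)=\pi_1(M\setminus J)\Big/\prod_c\gamma_{k+1}N_c .
\]
The group $\G_1(J)$ is Milnor's link group. For general $k$, compare the $k$-reduced groups of \cite{AMY}. The next two lemmas are essentially known.

\begin{lemma}\label{inv}
A self $C_k$-equivalence from $J\cup C$ to $J^*\cup C^*$ induces an isomorphism $\G_k(J)\to\G_k(J^*)$ that preserves the conjugacy classes of the meridians of $J$ and of the components of $C$.
\end{lemma}

\begin{proof}
Consider one move. It takes place in a ball meeting the link in $k+1$ arcs of one component. If that component belongs to $C$, then neither $J$ nor any homotopy class changes.

Otherwise the move replaces the trivial $(k+1)$-string link by a Brunnian one \cite{Ha}. Modulo $\gamma_{k+1}$, the group of a string link is free nilpotent on the top meridians \cite{St}. In the Brunnian case each longitude lies in $\gamma_k$, because it dies when any of the $k$ other meridians is killed. So the bottom meridians equal the top ones modulo $\gamma_{k+1}$. The group of the punctured boundary sphere therefore maps onto the two nilpotent quotients with the same kernel. Since the group of the string link maps into a single $N_c$, van Kampen's theorem finishes the proof.
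\end{proof}

\begin{lemma}[Milnor {\cite[Theorem 3]{Mi}}]\label{milnor}
Let $\Omega$ be a set of components of $J$. Suppose that two knots $K,K^*$ in $M\setminus J$ are conjugate in $\pi_1(M\setminus J)/\prod_{c\in\Omega}[N_c,N_c]$. Then $J\cup K$ and $J\cup K^*$ are related by isotopy and by self crossing changes of $K$ and of components in $\Omega$.
\end{lemma}

\begin{proof}
The group $[N_c,N_c]$ is normally generated by commutators of two meridians of $c$. A conjugate of such a commutator, or of its inverse, can be inserted into $K$ by a $C_2$-move with one leaf on $K$ and two on $c$. That move is realized by two self crossing changes of $c$. After finitely many insertions, $K$ is freely homotopic to $K^*$ in $M\setminus J$.
\end{proof}

Our links will be closed pure braids. Let $F$ be free on $x_0,x_1,\dots$, with one generator for each of finitely many strands. We identify a braid $\beta$ with its Artin automorphism, so that the group of its closure is $F/(\beta(x_i)=x_i)$; see \cite{Bi}. For $i<j$ the standard generator $A_{ij}$ conjugates $x_i$ and $x_j$ by $x_ix_j$, conjugates $x_l$ by $[x_i,x_j]$ for $i<l<j$, and fixes the other generators. Here conjugation by $g$ is $x\mapsto gxg^{-1}$.

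Fix a generator $c$. Let $F_c$ be the subgroup generated by the others, and $N$ the normal closure of $c$. Under conjugation, $N/[N,N]$ is the free left $\Z F_c$-module on $c$. Define a pure braid $\phi_c(\omega)$ for each $\omega\in F_c$ as follows. If $z$ is a generator, $\phi_c(z)$ is the $A_{ij}$ that involves the strands $z$ and $c$. In general,
\[
\phi_c(\omega\omega')=\phi_c(\omega')\circ\phi_c(\omega).
\]
Deleting the strand $c$ makes $\phi_c(\omega)$ trivial, and deleting a strand $z$ amounts to setting $z=1$ in $\omega$. Also, $\phi_c(\omega)$ fixes every generator that comes after $c$ and after all letters of $\omega$.

We use the right Fox derivatives $D_z$, which satisfy $D_z(\omega\omega')=D_z(\omega)\omega'+D_z(\omega')$. Put $\partial_z=(z-1)D_z$, so that $\omega-1=\sum_z\partial_z(\omega)$.

\begin{lemma}\label{push}
\begin{enumerate}
\item Modulo $[N,N]$, the braid $\phi_c(\omega)$ sends $c$ to $\omega\cdot c$, and sends any other generator $y$ to $(\theta_y(\omega)\cdot c)\,y$, where
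\[
\theta_y(\omega)=\sum_z\theta_y(z)D_z(\omega),\qquad \theta_y(z)\in\Z F_c\,(z-1).
\]
If $c\neq x_0$ and $t=x_0$, then $\theta_t(\omega)=(t-t^2)D_t(\omega)$.
\item Let $\rho$ be a homomorphism on $F$ with $\rho(N)$ abelian. If $\partial_z(\omega)\cdot\rho(c)=0$ in the module $\rho(N)$ for every generator $z\neq c$, then $\rho\circ\phi_c(\omega)=\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\phi_c(z)$ induces the identity on $F/N$, so it acts linearly on $N/[N,N]$, where it sends $c$ to $z\cdot c$. This gives the formula for the image of $c$, and the rule $\theta_y(\omega\omega')=\theta_y(\omega)\omega'+\theta_y(\omega')$. The rule implies the formula for $\theta_y(\omega)$.

The braid $\phi_c(z)$ fixes all generators modulo the normal closure of $[z,c]$, whose image in $N/[N,N]$ is $\Z F_c(z-1)\cdot c$. Hence $\theta_y(z)\in\Z F_c(z-1)$. Finally $\phi_c(z)$ fixes $t$ for $z\ne t$, while $\phi_c(t)$ sends $t$ to $(tct^{-1})(t^2c^{-1}t^{-2})\,t$. This proves (1), and (2) follows at once.
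\end{proof}

\section{Undecidability of link homotopy}

Let $M$ be as in Theorem \ref{main}. Put $\pi=\pi_1(M)$ and fix $t\in\pi$ of infinite order.

\begin{theorem}\label{homotopy}
There are a non-recursive set $\HH$ of positive integers and a computable sequence of links $L_n\subset M$ such that $L_n$ is link homotopic to $L_1$ if and only if $n\in\HH$.
\end{theorem}

We describe a machine and the links $L_n$, and then prove the two implications.

\subsection*{The machine}

Following Conway \cite{Co}, there is a function $f\colon\Z\to\Z$ of the form
\[
f(Pm+i)=Q_im+E_i\qquad(m\in\Z,\ 0\le i<P),
\]
with integers $P,Q_i>0$ and $E_i$, such that $f(1)=1$ and the set
\[
\HH=\{n\ge1: f^j(n)=1\text{ for some }j\ge0\}
\]
is not recursive. To obtain one, take a register machine with non-recursive halting set that empties its registers before halting. Assign distinct primes to the registers and to the non-halting instructions. Encode a stage of the computation by the prime of the current instruction, if any, times the register primes raised to their contents. A step multiplies the code by a positive rational number that depends only on its residue modulo the product $P$ of all the primes. Let $f$ be the identity on the residue classes that contain no code of a non-halting stage.

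A \emph{configuration} is a triple $(\sigma,m,n)$, where $m,n\in\Z$ and $\sigma$ is one of the \emph{states} $\alpha,\alpha',\delta_i,\delta_i'$ $(0\le i<P)$. Let $\sim$ be the equivalence relation generated by the following \emph{rules}, each of which applies for all $m$ and $n$:
\begin{align*}
(\alpha,m,n)&\sim(\alpha',m+1,n), & (\alpha',m,n)&\sim(\alpha,m,n-1),\\
(\delta_i,m,n)&\sim(\delta_i',m-P,n), & (\delta_i',m,n)&\sim(\delta_i,m,n+Q_i),\\
(\delta_i,i,n)&\sim(\alpha,0,n), & (\alpha,m,0)&\sim(\delta_i,m,E_i).
\end{align*}
Every rule has one of four forms:
\begin{align*}
&\text{(X1)}\quad(\sigma,m,n)\sim(\sigma',m+d,n), &&\text{(Y1)}\quad(\sigma,m,n)\sim(\sigma',m,n+d),\\
&\text{(X2)}\quad(\sigma,i,n)\sim(\sigma',i',n), &&\text{(Y2)}\quad(\sigma,m,i)\sim(\sigma',m,i').
\end{align*}

\begin{lemma}\label{machine}
For $n\geq 1$, we have $(\alpha,n,0)\sim(\alpha,1,0)$ if and only if $n\in\HH$.
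\end{lemma}

\begin{proof}
Consider the classes generated by the first two rows of rules. The classes with states $\alpha,\alpha'$ are indexed by the integers, and class $m$ contains $(\alpha,m,0)$ and $(\alpha,0,m)$. A class with states $\delta_i,\delta_i'$ contains at most one configuration $(\delta_i,m,E_i)$ and at most one configuration $(\delta_i,i,m')$. It contains both exactly when $m\equiv i \pmod P$ and $m'=f(m)$. So the third row induces on the $\alpha$-classes the equivalence relation generated by $m\sim f(m)$. As $f(1)=1$, the class of $1$ consists of the integers whose orbit reaches $1$.
\end{proof}

\subsection*{The links}

The \emph{main letters} are four \emph{markers} $p,p',q,q'$ and \emph{control letters} $s_1,\dots,s_r$. Taking $r$ large, identify the states with distinct words that contain each control letter once, begin with $s_1$ and end with $s_r$. Let $\bar\sigma$ be the reverse of the word $\sigma$. We use $t$ as one more letter, and write
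\[
y^{(j)}=t^jyt^{-j},\qquad \sigma(U)=[s_{i_1},[s_{i_2},\dots,[s_{i_r},U]\dots]]\quad\text{for }\sigma=s_{i_1}\cdots s_{i_r}.
\]

We list some equations $T=T'$, and call the corresponding words $R=TT'^{-1}$ \emph{relators}. For each control letter $s$ take
\begin{equation}\label{control}
s^{(1)}=s,\qquad [s,p']=1,\qquad [s,q']=1.
\end{equation}
For each rule take, according to its form,
\begin{equation}\label{rules}
\begin{aligned}
&\text{(X1)}\ \ \sigma(p)=\sigma'(p^{(d)}), &\quad&\text{(X2)}\ \ \sigma([p^{(i)},p'])=\sigma'([p^{(i')},p']),\\
&\text{(Y1)}\ \ \bar\sigma(q)=\bar\sigma'(q^{(d)}), &&\text{(Y2)}\ \ \bar\sigma([q^{(i)},q'])=\bar\sigma'([q^{(i')},q']).
\end{aligned}
\end{equation}
The \emph{support} of a word is the set of its letters other than $t$. The \emph{key} of a relator is its innermost, that is rightmost, letter. Thus the keys in \eqref{control} are $s,p',q'$, and those in \eqref{rules} are $p,p',q,q'$.

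For each relator $R$ introduce two \emph{auxiliary letters} $a_R,b_R$, and put $A_R=[a_R,b_R]$. Let $\Omega$ be the set of main and auxiliary letters. Order the relators as $R_1,R_2,\dots$, and let $F$ be the free group on
\[
t,\quad b_{R_1},\ a_{R_1},\ b_{R_2},\ a_{R_2},\ \dots,\quad\text{the main letters},\quad *
\]
in this order.

For a main letter $y$, let $\hat y$ be the result of applying $[A_R,\,\cdot\,]$ to $y$ once for each relator $R$ with key $y$, in some order. The supports of the $\hat y$ partition $\Omega$. If $T$ is a word in $t$ and the main letters, obtain $\hat T$ by replacing each main letter $y$ by $\hat y$. Put
\begin{gather*}
w=\hat s_1\cdots\hat s_r,\qquad X_m=[\hat p^{(m)},\hat p'],\qquad Y_n=[\hat q^{(n)},\hat q'],\\
\langle\sigma,m,n\rangle=[\hat\sigma(X_m),Y_n],\qquad z_n=\langle\alpha,n,0\rangle\,\langle\alpha,1,0\rangle^{-1}.
\end{gather*}

Let $\beta$ be the composite of the following pure braids, with those in (B1) applied first.
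\begin{itemize}
\item[(B1)] $\phi_{a_R}([t,b_R])$, for each $R$.
\item[(B2)] $\phi_y(A_R)$, for each $R$ and each main letter $y$ other than its key.
\item[(B3)] $\phi_c(A_{R_i})$, for $c\in\{a_{R_j},b_{R_j}\}$ and $i<j$.
\item[(B4)] $\phi_c(R)$, for each $R$ and $c\in\{a_R,b_R\}$.
\item[(B5)] $\phi_*(w)$.
\end{itemize}
Write the closure of $\beta$ as $O\cup J\cup K'$, where $O$ comes from the strand $t$, the link $J$ from the strands in $\Omega$, and $K'$ from the strand $*$. The exterior $V$ of the unknot $O$ is a solid torus with longitude $t$. By Lemma \ref{push}(1), $K'$ represents $w$ in $\pi_1(V\setminus J)$ when suitably oriented. Let $K_n$ be a knot in $V\setminus(J\cup K')$ that represents $z_nw$. A diagram of it can be drawn algorithmically from this word. All our words have exponent sum zero in $t$, so all these components are null-homotopic in $V$.

Choose a solid torus $W=S^1\times D^2$ in $M$ whose core represents $t\in\pi$. Let $D_1$ and $D_2$ be disjoint disks in the interior of $D^2$ that are exchanged by a reflection. Identify $V$ with $S^1\times D_1$ so that the longitude $t$ is the $S^1$ factor. Let $\bar J\subset S^1\times D_2$ be the reflected copy of $J$. Our links are
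\[
L_n=J\cup\bar J\cup K'\cup K_n .
\]
The copy $\bar J$ takes no part in the computation. It is there so that the obstruction will extend from $W$ to $M$.

\subsection*{A computation gives a link homotopy}

\begin{prop}\label{yes}
If $n\in\HH$, then $J\cup K'\cup K_n$ and $J\cup K'\cup K_1$ are related in $V$ by isotopy and by self crossing changes of components other than $K'$.
\end{prop}

\begin{proof}
By Lemma \ref{milnor}, it suffices to show that $z_nw$ and $w$ are conjugate in
\[
G=\pi_1(V\setminus(J\cup K'))\Big/\prod_{c\in\Omega}[N_c,N_c].
\]

\emph{Step 1: a Lie ring.} For nonempty $S\subset\Omega$ define abelian normal subgroups of $G$ by
\[
N_S=\bigcap_{c\in S}N_c,\qquad Z_S=N_S\cap\prod_{c\in\Omega\setminus S}N_c,
\]
and put $\LL_S=N_S/Z_S$. Note that $\LL_\Omega=N_\Omega$.

If $S$ and $S'$ meet, then $N_S$ and $N_{S'}$ commute. If they are disjoint, the commutator is a biadditive antisymmetric map $N_S\times N_{S'}\to N_{S\cup S'}$, and it sends $Z_S\times N_{S'}$ into $Z_{S\cup S'}$. The Jacobi identity also holds. Indeed, $[x,z]=(x-1)\cdot z$ in additive notation, and
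\[
[x,y]-1=\big((x-1)(y-1)-(y-1)(x-1)\big)x^{-1}y^{-1}.
\]
For $x\in N_S$ and $y\in N_{S'}$, the factor $x^{-1}y^{-1}$ can be dropped when this acts on an abelian normal subgroup, because $N_S$ and $N_{S'}$ are abelian and normal. So $\LL=\bigoplus\LL_S$ is a Lie ring, on which $t$ acts by automorphisms.

An element of $N_S$ is zero in $\LL_S$ if it dies when the letters of $\Omega\setminus S$ are killed. In that quotient we may use the relations $\beta_S(x)=x$, where $\beta_S$ is obtained from $\beta$ by deleting the strands in $\Omega\setminus S$.

\emph{Step 2: relations in $\LL$.} We claim that, for all relators $R,R'$ and every main letter $y$ other than the key of $R$,
\begin{equation}\label{four}
t\cdot A_R=A_R,\qquad[A_R,y]=0,\qquad[A_R,A_{R'}]=0,\qquad[A_R,R]=0.
\end{equation}
None of the sets $S$ below contains the support of any $\hat s$, since that support includes $s$ and both auxiliary letters of the relator $s^{(1)}s^{-1}$. So (B5) always disappears from $\beta_S$. Write $a=a_R$ and $b=b_R$.

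For $S=\{a,b\}$ we have $\beta_S=\phi_a([t,b])$. By Lemma \ref{push}(1), the relation $\beta_S(a)=a$ gives $[b^{(1)},a]=[b,a]$. Since $D_t([t,b])=(b-1)t^{-1}b^{-1}$, the relation $\beta_S(t)=t$ says that $[b,a^{(-1)}]$ is fixed by $t$. Its translate is $[b^{(1)},a]=[b,a]$. Hence $A_R$ is fixed by $t$.

For $S=\{y,a,b\}$ we have $\beta_S=\phi_y(A_R)\circ\phi_a([t,b])$. The factor applied first fixes $y$, because $y$ comes after $a$. So $\beta_S(y)=y$ gives $[A_R,y]=0$. The same argument with (B3) shows that $A_R$ commutes with $a_{R'}$ and $b_{R'}$ when $R'$ comes after $R$. By the Jacobi identity it commutes with $A_{R'}$.

Finally, let $S$ consist of the support of $R$ and just one letter $c\in\{a,b\}$. Then $\beta_S=\phi_c(R)$, so $[R,c]=0$. As this holds for both choices of $c$, we get $[A_R,R]=0$. This proves \eqref{four}.

\emph{Step 3: the relators hold for the $\hat y$.} By \eqref{four}, the derivations $\ad A_R$ commute with each other and with $t$, and $\ad A_R$ kills all translates of all main letters other than the key of $R$. So if $T$ is a bracket of translates of distinct main letters, then
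\[
\hat T=\Big(\prod\ad A_{R'}\Big)T,
\]
the product being over the relators whose keys lie in the support of $T$. For the two sides of a relator $R$, this product includes $\ad A_R$. Hence $\hat R=0$. In other words, equations \eqref{control} and \eqref{rules}, and their translates, hold in $\LL$ when each $y$ is replaced by $\hat y$. In particular each $\hat s$ is fixed by $t$ and commutes with $\hat p'$ and $\hat q'$.

\emph{Step 4: running the machine.} Let $B\subset N_\Omega$ be generated by the elements $[Z,\hat s]$, where $s$ is a control letter and $Z\in N_S$ with $S$ the complement of the support of $\hat s$. We claim that equivalent configurations give equal elements of $N_\Omega/B$.

We have $\hat\sigma(X_m)=[\hat\sigma(\hat p^{(m)}),\hat p']$. So by Step 3 a rule of form (X1) or (X2) does not change $\langle\sigma,m,n\rangle$. Next, when the supports of $\hat s$, $U$ and $U'$ partition $\Omega$,
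\[
[[\hat s,U],U']+[U,[\hat s,U']]=[\hat s,[U,U']]\in B .
\]
Applying this $r$ times gives
\[
\langle\sigma,m,n\rangle\equiv(-1)^r\,[X_m,\hat{\bar\sigma}(Y_n)]\pmod B,
\]
and the right side is unchanged by rules of form (Y1) and (Y2). This proves the claim. By Lemma \ref{machine}, $z_n\in B$.

An element $Z$ as above commutes with $N_\Omega$, and with $\hat s'$ for $s'\neq s$. So for $x\in N_\Omega$,
\[
Z(xw)Z^{-1}=x\,[Z,\hat s]\,w .
\]
The conjugacy class of $xw$ therefore depends only on $x$ modulo $B$, and $z_nw$ is conjugate to $w$.
\end{proof}

\subsection*{A link homotopy gives a computation}

\begin{prop}\label{rep}
There are a ring $\Lambda$, free as an abelian group, and a homomorphism $\rho\colon\pi_1(M\setminus(J\cup\bar J))\to\Lambda^\times$ with the following properties.
\begin{enumerate}
\item $\Lambda=\bigoplus_{S\subset\Omega}\Lambda_S$, where $\Lambda_S\Lambda_{S'}$ lies in $\Lambda_{S\cup S'}$ and is zero if $S$ meets $S'$. For $c\in\Omega$, a meridian of the component $c$, and a meridian of its mirror copy, map to $1\pm\chi_c$ with $\chi_c\in\Lambda_{\{c\}}$.
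\item There are orthogonal idempotents $e_0,\dots,e_4\in\Lambda_\emptyset$ with sum $1$ such that $e_i\Lambda e_j=0$ for $i<j$.
\item $\rho(w)=1+\kappa$ and $\rho(z_nw)=1+\kappa+\xi_n$, where $\kappa\in e_2\Lambda e_2$ and $\xi_n\in e_4\Lambda e_0$. If $\xi_n=0$, then $n\in\HH$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the ring.} Take the quiver with vertices $0,\dots,4$, with arrows
\[
0\xrightarrow{\ p'_g\ }1\xrightarrow{\ p_g\ }2\xrightarrow{\ q_g\ }3\xrightarrow{\ q'_g\ }4\qquad(g\in\pi),
\]
and with one loop at the vertex $2$ for each control letter. Compose paths from right to left. Let $\mathcal P$ be the path ring modulo the following relations, taken for each rule and all $g\in\pi$:
\begin{align*}
&\text{(X1)}\ \ \sigma p_g=\sigma'p_{gt^d}, &&\text{(X2)}\ \ \sigma p_{gt^i}p'_g=\sigma'p_{gt^{i'}}p'_g,\\
&\text{(Y1)}\ \ q_g\sigma=q_{gt^d}\sigma', &&\text{(Y2)}\ \ q'_gq_{gt^i}\sigma=q'_gq_{gt^{i'}}\sigma'.
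\end{align*}
Each relation equates two paths, so $\mathcal P$ has a basis of equivalence classes of paths. Since $t$ has infinite order, two paths of the form $q'_1q_{t^n}\sigma p_{t^m}p'_1$ are equivalent exactly when the configurations $(\sigma,m,n)$ are. The group $\pi$ acts on $\mathcal P$ by left multiplication on the subscripts.

For a main letter $y$, let $\mathcal D_y$ be the ring generated by a symbol $v_y$ and by the $a_R,b_R$ with $R$ of key $y$, subject to the following relations. Letters belonging to different relators commute, monomials with a repeated generator vanish, and $v_ya_R=v_yb_R=0$. Put $\mathcal D=\bigotimes_y\mathcal D_y$, and let $\Lambda$ be the skew group ring $(\mathcal P\otimes\mathcal D)\rtimes\pi$. Grade it by the generators of $\mathcal D$ that occur, counting $v_y$ as $y$. The vertices give the idempotents in (2).

Define $\rho$ on the letters by $\rho(t)=t$ and $\rho(c)=1+\chi_c$. Here $\chi_c$ is $c_1\otimes v_c$ for a marker, $c\otimes v_c$ for a control letter, and $1\otimes c$ for an auxiliary letter. The ideal generated by $\chi_c$ has square zero. Hence the normal closure of $\rho(c)$ is abelian, and a group commutator of translates of distinct letters maps to $1$ plus the corresponding ring commutator.

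In $\mathcal P$ we have $\sigma(p_g)=\sigma p_g$ and $\bar\sigma(q_g)=(-1)^rq_g\sigma$, and similarly for the other brackets in \eqref{control} and \eqref{rules}. So $\rho(R)=1$ for every relator $R$.

\emph{Step 2: $\rho$ is defined on $\pi_1(V\setminus J)$.} We check the criterion of Lemma \ref{push}(2) for each braid $\phi_c(\omega)$ in (B1)--(B4).

In (B2) and (B3), $\rho(c)$ commutes with the images of both letters of $\omega$, so the criterion holds.

In (B1) and (B4) we have $\rho(\omega)=1$, so $\sum_z\partial_z(\omega)\cdot\rho(c)=0$. It is enough to show that all but one of these terms vanish. If $\omega$ is $[t,b_R]$ or $s^{(1)}s^{-1}$, then $t$ commutes with $\rho(c)$ and with the image of the other letter of $\omega$. So the term with $z=t$ vanishes, and only one term remains.

Now let $\omega=R=TT'^{-1}$ be any other relator. Let $I_y\subset\Z F_c$ be the ideal generated by $y-1$, and put $I=\sum_yI_y^2$, summing over the main letters. Then $I$ annihilates $\rho(c)$. We have $\partial_zI_y\subset I_y$, and $\partial_z(xx')=\partial_z(x)x'$ when $x$ has augmentation zero. So $\partial_zI\subset I$, and we may compute modulo $I$.

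Modulo $I$, we have $R-1\equiv(T-1)-(T'-1)$. Moreover $T-1$ is congruent to the corresponding ring commutator of elements $y^{(j)}-1$, and so is $T'-1$ unless $T'=1$. Expand these into monomials. Applying $\partial_z$ to a monomial changes only its first factor. All translates of main letters other than the key of $R$ commute with $\rho(c)$, so only monomials whose last factor is the key can contribute. In a right-normed bracket there is one such monomial, namely the one with its factors in the written order. Its first factor is $s-1$ for a control letter $s$, and $s$ is the same for $T$ and $T'$, because all states begin with $s_1$ and end with $s_r$. So $\partial_z(R)\cdot\rho(c)=0$ for $z\neq s$, as required.

\emph{Step 3: extension to $M$.} Define $\rho$ on the complement of $\bar J$ in $S^1\times D_2$ by composing with the reflection, using symmetric base paths. The region of $W$ outside the two small solid tori is the product of $S^1$ and a pair of pants. So $\rho$ extends over $W\setminus(J\cup\bar J)$. The reflection reverses orientation, so the meridians of the two small solid tori have inverse images, and the meridian of $W$ maps to $1$. Thus on $\partial W$ the homomorphism $\rho$ agrees with the natural map to $\pi\subset\Lambda^\times$. We use that map on the rest of $M$. This gives $\rho$ and proves (1).

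\emph{Step 4: the values of $\rho$.} Each $\rho(\hat s)-1$ lies in $e_2\Lambda e_2$, and hence so does $\kappa$. A direct computation gives
\[
\rho\langle\sigma,m,n\rangle=1+q'_1q_{t^n}\sigma p_{t^m}p'_1\otimes\Delta,\qquad
\Delta=\bigotimes_y\Big(\prod_{R\text{ of key }y}(a_Rb_R-b_Ra_R)\Big)v_y\neq0 .
\]
So $\xi_n=\rho(z_n)-1$ lies in $e_4\Lambda e_0$, and it vanishes only if $(\alpha,n,0)\sim(\alpha,1,0)$. Since $\xi_n\kappa=0$, Lemma \ref{machine} gives (3).
\end{proof}

\begin{lemma}\label{corner}
In a ring with idempotents as in Proposition \ref{rep}(2), suppose that $\kappa+\xi=g\kappa h$, where $\kappa=e_2\kappa e_2$, $\xi=e_4\xi e_0$, and $g,h$ are units. Then $\xi=0$.
\end{lemma}

\begin{proof}
Multiplying by $e_4$ on the left and $e_2$ on the right gives $(e_4g\kappa)(e_2he_2)=0$. By triangularity, $(e_2he_2)(e_2h^{-1}e_2)=e_2$. So $e_4g\kappa=0$, and $\xi=e_4(\kappa+\xi)=e_4g\kappa h=0$.
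\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy}]
If $n\in\HH$, apply Proposition \ref{yes}. Conversely, suppose that $L_n$ is link homotopic to $L_1$. The knots $K'$ and $K_1$ are conjugate in $\G_1(J\cup\bar J)$, since both represent $w$. By Lemma \ref{inv}, so are $K'$ and $K_n$. By Proposition \ref{rep}(1), $\rho$ factors through this group. Hence $\kappa+\xi_n$ is conjugate to $\kappa$. Lemma \ref{corner} gives $\xi_n=0$, so $n\in\HH$.
\end{proof}

\section{Undecidability of self $C_k$-equivalence}

\begin{theorem}\label{main}
Let $M$ be an orientable $3$-manifold whose fundamental group has an element of infinite order, and let $k\geq1$. There is a computable sequence of links in $M$ for which no algorithm decides, given $n$, whether the $n$th link is self $C_k$-equivalent to the first. All components are null-homotopic, and their number is bounded independently of $M$, $k$ and $n$.
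\end{theorem}

The case $k=1$ is Theorem \ref{homotopy}. For $k\geq2$ we use a satellite operation that turns self crossing changes into self $C_k$-equivalences but retains the obstruction.

Let $T$ be a solid torus, with meridian $\mu$ and longitude $\ell$. Bing double its core, then Bing double one of the two new components, and continue until $k$ doublings have been made. This gives components $u_k,\dots,u_1,u'$, where $u_1$ and $u'$ arise at the last step. Arrange that a segment $D^2\times[0,1]$ of $T$ contains exactly one clasp from each doubling, each nested in a finger of the previous one. One end of this \emph{clasp segment} meets the link only in two points of $u_k$. Join $u_1,\dots,u_k$ into a knot $u$ by $k-1$ bands that avoid the clasp segment. Our pattern is $\Pi=u\cup u'$.

Let $m$ and $m'$ be meridians of $u$ and $u'$. A \emph{$k$-bracket on $g$} is an element
\[
[m_1,[m_2,\dots,[m_k,g_1]\dots]],
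\]
where each $m_i$ is conjugate to $m^{\pm1}$ and $g_1$ is conjugate to $g^{\pm1}$. Conjugates and inverses of $k$-brackets on $g$ are again $k$-brackets on $g$.

\begin{prop}\label{pattern}
\begin{enumerate}
\item If two links in $S^3$ differ by a self crossing change of a component, then their satellites with pattern $\Pi$ on that component are self $C_k$-equivalent. Here we use zero framings, and the equivalence is supported near the link and the crossing ball.
\item Embed $T$ in $S^3$ in the standard way. For any elements $x,x'$ of a nilpotent group, there is a homomorphism from $\pi_1(S^3\setminus\Pi)$ to $\langle x,x'\rangle$ that sends $m$ to $x$, $m'$ to $x'$, and $\mu$ to a $k$-bracket on $x'$.
\item $\G_k(u\subset T)\cong(\langle\ell\rangle*\langle m\rangle)/\gamma_{k+1}N$, where $N$ is the normal closure of $m$. In this group $\mu$ is trivial and $u'$ is a $k$-bracket on $\ell$.
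\end{enumerate}
\end{prop}

\begin{proof}
(1) Slide the pattern so that one branch of the crossing carries the clasp segment, and the other carries just two strands of $u$. The crossing change then passes these two strands, one at a time, across the clasp segment. Each pass is obtained from a crossing change by $k$ successive doublings of a string, so it is a $C_{k+1}$-move \cite{Ha, TY}. Of its $k+2$ strings, $k+1$ belong to $u$. By \cite[Proposition 3.1]{FY}, surgery on a simple tree clasper with at least $k+1$ leaves on one component is a self $C_k$-equivalence. The framing changes by $\pm2$, and we restore it by changing the crossing of a kink in the same way.

(2) A Bing double and the meridian of its solid torus form the Borromean rings. Applying this at each step shows that $u_1\cup\dots\cup u_k\cup u'$ is a trivial link in $S^3$, in whose group $\mu$ is a right-normed bracket of meridians of $u_k,\dots,u_1,u'$, up to conjugating and inverting entries. The bands make $\Pi$ bound two ribbon disks in $B^4$. Their complement has $H_1=\Z^2$ and $H_2=0$. By Stallings' theorem \cite{St}, its nilpotent quotients are free nilpotent on $m$ and $m'$. The bands miss $\mu$, so $\mu$ is a $k$-bracket on $m'$ in this complement.

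(3) The link $u_1\cup\dots\cup u_k$ is a trivial link in a ball in $T$. By the symmetry of the Borromean rings, $u'$ is a right-normed bracket of meridians of $u_1,\dots,u_k$ and $\ell$ in its complement, again up to conjugating and inverting entries. The bands make $u$ bound a ribbon disk in $T\times[0,1]$. In the complement $Y$ of this disk, $\mu$ is trivial and $u'$ is a $k$-bracket on $\ell$.

Pass to the infinite cyclic covers induced from $T$. The covers of $T\setminus u$ and of $Y$ have first homology freely generated by the lifts of $m$, and the cover of $Y$ has $H_2=0$. By Stallings' theorem, the maps from $\pi_1(T\setminus u)$ and from $\langle\ell\rangle*\langle m\rangle$ to $\pi_1(Y)$ both become isomorphisms after factoring out $\gamma_{k+1}$ of the normal closure of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\geq2$. Obtain $L_n^k$ from $L_n$ by replacing $K_n$ and each component of $J$ by its satellite with pattern $\Pi$, using the zero framings in $V\subset S^3$. Write $J^k$ for the satellite of $J$, and $u\cup u'$ for the satellite of $K_n$. If $n\in\HH$, then $L_n^k$ is self $C_k$-equivalent to $L_1^k$ by Propositions \ref{yes} and \ref{pattern}(1). We prove the converse.

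\emph{Step 1: a representation for $J^k\cup\bar J$.} For $c\in\Omega$, let $\mathcal U_c$ be the ring generated by $U_c$ and $\nu_c$, with relations $U_c^{k+1}=\nu_cU_c=\nu_c^2=0$. Put $\Lambda'=\Lambda\otimes\bigotimes_c\mathcal U_c$. The elements $x=1+U_c$ and $x'=1+\chi_c\nu_c$ generate a nilpotent group. Let $h_c$ be the homomorphism given for them by Proposition \ref{pattern}(2). Then
\[
h_c(\mu)=1+\chi_c\varepsilon_c,\qquad\text{where }\varepsilon_c=\pm U_c^k\nu_c .
\]
Multiplying $\Lambda_S$ by $\prod_{c\in S}\varepsilon_c$ defines an injective ring homomorphism $\iota\colon\Lambda\to\Lambda'$.

Let $\lambda_c$ be the zero-framed longitude of $c$. The element $\iota\rho(\lambda_c)$ commutes with $x$, because $\varepsilon_c$ commutes with $U_c$. It commutes with $x'$, because $\rho(\lambda_c)$, and hence each of its homogeneous parts, commutes with $\chi_c$. So on the complement of the pattern in the solid torus around $c$ we can define a homomorphism
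\[
\eta\longmapsto h_c(\eta)\,\iota\rho(\lambda_c)^{\text{winding number of }\eta}.
\]
It agrees with $\iota\rho$ on the boundary torus. Together these give a homomorphism
\[
\rho'\colon\pi_1(M\setminus(J^k\cup\bar J))\to\Lambda'^\times .
\]
Each meridian maps into $1+\mathfrak a$ for an ideal $\mathfrak a$ with $\mathfrak a^{k+1}=0$. Let $Q$ be the image of $\rho'$.

\emph{Step 2: adding $u$.} Let $\Gamma$ be the group of affine maps $x\mapsto gx+b$ of $\Lambda'[U]/(U^k)$, where $U$ is central and $g\in Q\cdot\langle1+U\rangle$. Regard $Q$ as a group of linear maps in $\Gamma$, and send the meridian $m$ of $u$ to the map $x\mapsto(1+U)x+1$. The normal closure of this element has class at most $k$. By Proposition \ref{pattern}(3) and van Kampen's theorem, we obtain a homomorphism $\pi_1(M\setminus(J^k\cup\bar J\cup u))\to\Gamma$. It sends $K'$ to $\rho'(w)$, and the longitude $\ell$ of the solid torus around $K_n$ to $\rho'(z_nw)$, up to conjugacy. For each of the other meridians, writing affine maps as $2\times2$ matrices and using $\mathfrak a^{k+1}=0$ shows that its normal closure in $\Gamma$ also has class at most $k$. So the homomorphism factors through $\G_k(J^k\cup\bar J\cup u)$.

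We compute a $k$-bracket on an element $g\in Q$ in the group $\Gamma$. Modulo $U$, a conjugate of $m^{\pm1}$ is translation by an element of $\pm Q$. So the innermost commutator is a translation, by an element congruent modulo $U$ to $h_1(g-1)h_2$, with $h_1,h_2$ units of $\Lambda'$. Each further commutator multiplies this by $(1+U)^{\pm1}-1$. The $k$-bracket is therefore translation by
\begin{equation}\label{translation}
\pm U^{k-1}h_1(g-1)h_2 .
\end{equation}

\emph{Step 3: the obstruction.} Suppose that $L_n^k$ is self $C_k$-equivalent to $L_1^k$. Work in $\G_k(J^k\cup\bar J\cup u)$. By Proposition \ref{pattern}(3), $u'$ is a $k$-bracket on $\ell$, and the meridian of the solid torus around $K_n$ is trivial. For $n=1$ it follows that $\ell$ is conjugate to $K'$, so $u'$ is a $k$-bracket on $K'$. By Lemma \ref{inv}, the same is true for our $n$.

Thus the image of $u'$ in $\Gamma$ is a $k$-bracket both on $\rho'(z_nw)$ and on $\rho'(w)$. By \eqref{translation},
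\[
\iota(\kappa)+\iota(\xi_n)=g\,\iota(\kappa)\,h
\]
for some units $g,h$ of $\Lambda'$. Lemma \ref{corner} applies to $\Lambda'$ and gives $\iota(\xi_n)=0$. Hence $\xi_n=0$ and $n\in\HH$.

The link $L_n^k$ has $3|\Omega|+3$ components, all null-homotopic, and $|\Omega|$ depends only on the function $f$.
\end{proof}

\section{Further results}

The theorem rules out a classification by invariants in a strong sense.

\begin{cor}\label{noinv}
Let $M$ and $k$ be as in Theorem \ref{main}. Let $v_1,v_2,\dots$ be integer-valued invariants of self $C_k$-equivalence in $M$ such that $v_j(L)$ can be computed from $j$ and $L$. Then there are links that are not self $C_k$-equivalent but agree on every $v_j$.
\end{cor}

\begin{proof}
The set $\HH$ is recursively enumerable. If the $v_j$ distinguished all inequivalent links in our sequence, its complement would be recursively enumerable too, and $\HH$ would be recursive.
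\end{proof}

\begin{example}\label{sphere}
Consider links in $S^3$ whose first component is unknotted. Allow ambient isotopy, and self $C_k$-moves on every component except the first. This relation is undecidable for each $k\geq1$.

To see this, take $M=S^3\setminus O$ and add $O$ as a first component to the links of Theorem \ref{main}. The equivalences for $n\in\HH$ do not move $O$. For the converse we used only the isomorphisms of Lemma \ref{inv}, and an ambient isotopy of $S^3$ induces such an isomorphism whether or not it moves $O$.
\end{example}

For $k=1$, allowing self crossing changes on the first component as well makes the problem decidable, by \cite{HL}. So a single unknotted component accounts for the whole difference.

Our links have a very large number of components, and it would be good to know the least number for which link homotopy in the solid torus is undecidable. The method also says nothing about manifolds with finite fundamental group, where there is no room for a counter. Finally, concordance implies link homotopy, so the links $L_n$ with $n\notin\HH$ are not concordant to $L_1$. I do not know whether the construction can be refined so that the links with $n\in\HH$ are concordant to $L_1$. That would show that link concordance in the solid torus is undecidable.

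\end{document}
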